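\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\I}{\mathcal I}
\newcommand{\Sp}{\textup{Sp}}
\newcommand{\Res}{\textup{Res}}
\newcommand{\Odd}{\textup{Odd}}
\newcommand{\Mct}{M^{\textup{ct}}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\G}{\Gamma}
\newcommand{\D}{\Delta}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\To}{\longrightarrow}

\title{The first non-algebraic homology group of the Torelli group}
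\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We show for every $g\ge 3$ that $H_{g-1}(\I_g;\Q)$, the homology of the Torelli group in degree $g-1$, is not an algebraic representation of $\Sp(2g,\Z)$. Gaifullin proved that all lower homology groups are algebraic, so his range is optimal in every genus. The case $g=3$ answers his question about $H_2(\I_3;\Q)$ in the negative. Along the way we show that $g-1$ is the first degree in which the mapping class group and its level $2$ subgroup have different cohomology with algebraic coefficients. The new classes come from odd theta characteristics.
\end{abstract}
\tableofcontents

\section{Introduction}
For $r\in\{0,1\}$, let $F_{g,r}$ be a compact connected oriented surface with genus $g$ and $r$ boundary circles, and let $\G_{g,r}$ be its mapping class group. We omit $r$ when it is $0$, and we assume $g\ge3$ throughout. The action on $H_1(F_{g,r};\Z)$ gives an exact sequence
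\begin{equation}\label{e:torelli}
1\To \I_{g,r}\To \G_{g,r}\To \Sp(2g,\Z)\To 1,
\end{equation}
whose kernel is the Torelli group. Thus $\Sp(2g,\Z)$ acts on $H_k(\I_{g,r};\Q)$. A finite-dimensional representation of $\Sp(2g,\Z)$ over $\Q$ is called \emph{algebraic} if it extends to a representation of the algebraic group $\Sp_{2g}$. Transvections act unipotently in such a representation. Gaifullin \cite{G2} proved:
\begin{equation}\label{e:gaif}
H_k(\I_{g,r};\Q)\text{ is finite-dimensional and algebraic for }k\le g-2.
\end{equation}
This paper is about the next degree.

We need two representations. Put $H=H_1(F_g;\Q)$. For $m\le g$, let $V_{1^m}$ be the kernel of the contraction $\Lambda^mH\to\Lambda^{m-2}H$; it is irreducible and algebraic. Set
\[
V=\begin{cases}V_{1^g}&\text{if $g$ is even,}\\ V_{1^{g-2}}&\text{if $g$ is odd.}\end{cases}
\]
Next, let $\Odd$ be the set of quadratic refinements of the intersection form on $H_1(F_g;\F_2)$ with Arf invariant $1$. It has $2^{g-1}(2^g-1)$ elements, and $G=\Sp(2g,\F_2)$ permutes them doubly transitively. So the subspace $\Theta\subset\Q[\Odd]$ of vectors with coordinate sum zero is an absolutely irreducible representation of $G$. We let $\Sp(2g,\Z)$ act on it through $G$.

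Our main theorem is the following.

\begin{thm}\label{t:main}
Let $g\ge3$ and $r\in\{0,1\}$. There is a surjection of $\Sp(2g,\Z)$-modules
\[
H_{g-1}(\I_{g,r};\Q)\To V\otimes\Theta .
\]
The transvection along any primitive vector has $-1$ as an eigenvalue on this quotient. In particular $H_{g-1}(\I_{g,r};\Q)$ is not algebraic, and it is not a union of algebraic representations.

As a consequence, $g-1$ is the smallest $k$ for which $H_k(\I_{g,r};\Q)$ fails to be a finite-dimensional algebraic representation.
\end{thm}

Let $\G_g[2]$ be the kernel of $\G_g\to G$. The same classes locate the degree at which twisted cohomology starts to see level $2$ structures.

\begin{cor}\label{c:level}
The restriction $H^k(\G_g;W)\to H^k(\G_g[2];W)$ is an isomorphism for all algebraic $W$ when $k\le g-2$. It is not surjective for $k=g-1$ and $W=V$: the cokernel contains $\Theta$.
\end{cor}

The first sentence of the corollary follows from \eqref{e:gaif} and Borel's theorem, see Lemma \ref{l:level}. The second is new.

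We will find the classes through their residues at the boundary of moduli space. Let $M$ be the moduli stack of smooth genus $g$ curves with a level $2$ structure, so that $H^*(M;V)=H^*(\G_g[2];V)$. Let $X=M\cup\D$ be obtained by adding the curves $C\cup_yE$ with a single node $y$, where $C$ is smooth of genus $g-1$ and $E$ is smooth of genus $1$. Then $X$ is smooth, $\iota:\D\to X$ is a smooth divisor, and $V$ extends to a local system on $X$. The Gysin sequence
\begin{equation}\label{e:gysin}
H^{g-1}(M;V)\xrightarrow{\ \Res\ }H^{g-2}(\D;V)\xrightarrow{\ \iota_*\ }H^g(X;V)
\end{equation}
is exact and $G$-equivariant. Sections \ref{s:relation} and \ref{s:cycle} are devoted to the following result, in which $T=(\R/\Z)^{g-2}$ and $B$ is a closed disc centred at $0\in\C$.

\begin{thm}\label{t:residue}
There are classes $\rho_\de\in H^{g-2}(\D;V)$, for $\de\in\Odd$, and a map $f:T\times B\to X$, with these properties.
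\begin{itemize}
\item[$(i)$] $\gamma\rho_\de=\rho_{\gamma\de}$ for $\gamma\in G$, and $\iota_*\rho_\de$ does not depend on $\de$.
\item[$(ii)$] $f^{-1}(\D)=T\times\{0\}$, and $f$ is transverse to $\D$. The homomorphism $\pi_1(T\times\partial B)\to\G_g[2]$ induced by $f$ lifts to $\I_{g,1}$.
\item[$(iii)$] For some $\de,\de'\in\Odd$, the class $\rho_\de-\rho_{\de'}$ is nonzero on $T\times\{0\}$.
\end{itemize}
\end{thm}

Granting this, we can prove the two statements above.

\begin{proof}[Proof of Theorem \ref{t:main} and of the second part of Corollary \ref{c:level}]
By $(i)$, the assignment $\de\mapsto\rho_\de$ restricts to a $G$-map from $\Theta$ to $\ker\iota_*$, which is the image of $\Res$. As $G$ is finite, it lifts to a $G$-map
\[
\beta:\Theta\To H^{g-1}(\G_g[2];V).
\]
The Gysin sequence is natural for $f$, by $(ii)$. So the pullback of $\beta(\de-\de')$ to $T\times\partial B$ has residue $f^*(\rho_\de-\rho_{\de'})$, and this is nonzero by $(iii)$. Hence $\beta$ is injective. The image of $H^{g-1}(\G_g;V)$ consists of $G$-invariant classes, so the claim in the corollary follows.

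By $(ii)$, the pullback to $T\times\partial B$ factors through both $\I_g$ and $\I_{g,1}$. Therefore the composite
\[
\Theta\xrightarrow{\ \beta\ }H^{g-1}(\G_g[2];V)\To H^{g-1}(\I_{g,r};\Q)\otimes V
\]
is nonzero, and it is $\Sp(2g,\Z)$-equivariant. Since $V$ is self-dual, we obtain a nonzero equivariant map $V\otimes\Theta\to H^{g-1}(\I_{g,r};\Q)$.

The level $2$ subgroup of $\Sp(2g,\Z)$ is Zariski dense, so it acts absolutely irreducibly on $V$, and it acts trivially on $\Theta$. Hence $V\otimes\Theta$ is irreducible and our map is injective. As $V\otimes\Theta$ is self-dual, dualizing gives the surjection.

The transvection along a primitive vector acts on $\Odd$ as a nontrivial involution, so it has the eigenvalue $-1$ on $\Theta$. It also fixes a nonzero vector of $V$. It therefore has the eigenvalue $-1$ on $V\otimes\Theta$, which is impossible for a quotient of a union of algebraic representations. The last assertion of the theorem now follows from \eqref{e:gaif}.
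\end{proof}

The idea behind Theorem \ref{t:residue} is this. An odd theta characteristic $\de$ gives $g-1$ points on each curve. The $g$th elementary symmetric function of $g-1$ variables is zero, and applying this to the Abel--Jacobi classes of the points gives a relation in $H^g(X;\Lambda^gH)$. Over $M$, the $V$-component of the relation does not depend on $\de$. Its boundary term does, because the number of points that move onto $E$ depends on the parity of $\de$ on $E$. The classes $\rho_\de$ are these boundary terms.

Two things are not proved here. We do not decide whether $H_k(\I_g;\Q)$ is finite-dimensional for $g\ge4$ and $g-1\le k\le 2g-4$, and we say nothing about algebraicity for $g\le k\le2g-4$. Theorem \ref{t:main} does constrain the first problem. The proof of \eqref{e:gaif} shows that transvections act unipotently, and that statement is false in degree $g-1$.

\vspace{0.3cm}
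We end the introduction with the background. Church and Farb \cite{CF1} conjectured that for fixed $k$ and large $g$ the groups $H_k(\I_{g,1};\Q)$ are finite-dimensional, algebraic and representation stable. Boldsen and Dollerup \cite{BD} proved the surjectivity part of stability for $k=2$, and singled out algebraicity (their ``rationality'') as one of the conditions left open. Minahan and Putman \cite{MP} proved it for $k=2$ and $g\ge6$. Gaifullin \cite{G2} then proved \eqref{e:gaif}, using Minahan's theorem on the complex of homologous curves \cite{Mi}. This made the stable computation of Kupers and Randal-Williams \cite{KRW} unconditional.

In the other direction, $H_1(\I_2;\Q)$ is infinite-dimensional \cite{Me}, and $H_k(\I_g;\Z)$ is infinitely generated for $2g-3\le k\le3g-5$ \cite{BBM,G1}. To our knowledge, no non-algebraic class was known below degree $2g-3$. Recently Gaifullin \cite{G3} showed that $H_2(\I_3;\Z)$ is finitely generated, and asked whether $H_2(\I_3;\Q)$ is algebraic. For $g=3$, Theorem \ref{t:main} gives the quotient $H\otimes\Theta$ of dimension $6\cdot27$, so the answer is no. The minimal polynomial of a transvection on $H_2(\I_3;\Q)$, which he also asks about, is divisible by $t+1$. Corollary \ref{c:level} marks the limit of the independence of level that Putman \cite{Pu} established in a stable range.

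Several ingredients are borrowed. The class $a$ below and the fibre integrals of its powers are those of Morita \cite{Mo} and Kawazumi \cite{Ka}. Deriving relations on a Jacobian from divisors of small degree goes back to Colombo and van Geemen \cite{CvG}. Evaluating Abel--Jacobi classes on tori of commuting mapping classes is the method of Church and Farb \cite{CF2}. The new step is to compare the relations given by different theta characteristics.

\section{A relation attached to an odd theta characteristic}\label{s:relation}

\subsection{Abel--Jacobi classes and preliminaries}
Our moduli spaces are Deligne--Mumford stacks over $\C$, and all coefficients are local systems of $\Q$-vector spaces. Proper maps between smooth stacks then have Gysin maps, which satisfy the projection formula and commute with restriction to open subsets.

Let $\Mct\supset X$ be the stack of genus $g$ curves of compact type with a level $2$ structure. It is an \'etale $G$-cover of the stack without level structure. Let $\pi:\cC\to\Mct$ be the universal curve, $\omega_\pi$ its relative dualizing sheaf, and $K=c_1(\omega_\pi)$. The first homology groups of the fibres form a local system, which we call $H$. Integration over the fibre $\pi_*$ commutes with base change, and on a singular fibre it is the sum of the integrals over the components. We do not change notation when we pull back to another base.

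\begin{lem}\label{l:a}
There is a $G$-invariant class $a\in H^1(\cC;H)$ whose restriction to each fibre $Y$ is the identity element of $H^1(Y;H_1(Y;\Q))$.
\end{lem}
\begin{proof}
In the Leray spectral sequence of $\pi$, the identity lies in $E_2^{0,1}$, and the only obstruction to lifting it is its image under $d_2$ in $H^2(\Mct;H)$. This image is in the kernel of $\pi^*$. But $\pi^*$ is injective, since $\pi_*(K\cdot\pi^*x)=(2g-2)x$. So a lift exists, and we average it over $G$.
\end{proof}

We work in the rings $H^*(-;\Lambda^*H)$, with the Koszul sign rule, so that elements of even total degree are central. In particular $a$ is central, and it is nilpotent. For an element $x$ of such a ring, $x_k$ denotes its component with coefficients in $\Lambda^kH$. If $\Omega\in\Lambda^2H$ is the invariant bivector, then
\begin{equation}\label{e:lefschetz}
\Lambda^gH=V_{1^g}\oplus(\Omega\wedge V_{1^{g-2}})\oplus(\Omega^2\wedge V_{1^{g-4}})\oplus\cdots.
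\end{equation}
We write $x^V$ for the projection of $x_g$ to the summand isomorphic to $V$.

\begin{defn}
For a degree $2$ rational class $\xi$ on a family of curves of compact type, put $\Phi(\xi)=\pi_*\big(\xi\cdot\log(1+a)\big)$. Let $\cE\subset\cC|_X$ be the divisor formed by the genus $1$ components over $\D$. Define
\[
A=\exp\Phi(K/2),\qquad \Psi=\pi_*\log(1+a),\qquad \varphi=(\pi|_{\cE})_*\log(1+a).
\]
\end{defn}

The classes $A$ and $\Psi$ live on $\Mct$, the class $\varphi$ lives on $\D$, and all three are $G$-invariant. The components $\Phi(\xi)_k$ and $A_k$ have cohomological degree $k$, while $\Psi_k$ and $\varphi_k$ have degree $k-2$. The map $\Phi$ is linear, and
\begin{equation}\label{e:phi}
\Phi(\pi^*\nu)=\nu\Psi,\qquad \Phi([\eps\cE])=\iota_*(\eps\varphi)
\end{equation}
for a degree $2$ class $\nu$ on the base and a locally constant integer function $\eps$ on $\D$.

\begin{lem}\label{l:newton}
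Let $S$ be smooth and connected, with a morphism to $\Mct$. Let $D$ be an effective Cartier divisor on the family over $S$ which is finite over $S$ and avoids the nodes. Suppose that on each fibre $D$ is twice a divisor of degree $d$. Then $\big(\exp\Phi([D]/2)\big)_k=0$ for $k>d$.
\end{lem}
\begin{proof}
The locus of tuples $(s,p_1,\ldots,p_d)$ with $D_s=2(p_1+\cdots+p_d)$ is finite and surjective over $S$. Let $S'$ be a resolution of a component that dominates $S$. Pullback from $S$ to $S'$ is injective in cohomology, because following it by the Gysin map is multiplication by the degree. Over $S'$ the $p_i$ are sections, and $D=2\sum_ip_i(S')$. Hence
\[
\exp\Phi([D]/2)=\exp\sum_{i=1}^d\log(1+p_i^*a)=\prod_{i=1}^d(1+p_i^*a),
\]
which has no component in $\Lambda^kH$ for $k>d$.
\end{proof}

We also need two known facts about low degrees.

\begin{lem}\label{l:level}\quad
\begin{itemize}
\item[$(i)$] If $k\le g-2$ and $W$ is algebraic, then $G$ acts trivially on $H^k(\G_g[2];W)$. Equivalently, $H^k(\G_g;W)\to H^k(\G_g[2];W)$ is an isomorphism.
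\item[$(ii)$] If $W$ is irreducible and algebraic, and $W\not\cong V_{1^3}$, then $H^1(\G_g;W)=0$.
\end{itemize}
\end{lem}
\begin{proof}
Part $(ii)$ is due to Hain \cite{Ha}. For $(i)$, we use Borel's theorem \cite{Bo} with the range given in \cite{LS,Ts}: if $W'$ is algebraic and $p\le g-2$, then restriction from $\Sp(2g,\Z)$ to a subgroup of finite index is an isomorphism on $H^p(-;W')$. By \eqref{e:gaif} we may take $W'=H^q(\I_g;\Q)\otimes W$ for $q\le g-2$. So $G$ acts trivially on the terms $E_2^{p,q}$, $p+q\le g-2$, of the Hochschild--Serre spectral sequence for $\I_g\subset\G_g[2]$. As $G$ is finite, it acts trivially on the abutment in these degrees.
\end{proof}

\subsection{Odd theta characteristics near the boundary}\label{ss:theta}
On a smooth curve with a level $2$ structure, each $\de\in\Odd$ determines a theta characteristic $\theta_\de$, that is, a square root of the canonical bundle. The number $h^0(\theta_\de)$ is odd, and all odd theta characteristics arise in this way \cite{Mu}.

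We recall how theta characteristics degenerate \cite{Co}. Take a curve of compact type, and choose one of the two branches at each node. For a component $Y$, let $N_Y$ be the sum of the nodes whose chosen branch lies on $Y$. In a versal deformation, we can twist $\omega_\pi$ by components of the singular fibres so that its restriction to each $Y$ becomes $K_Y(2N_Y)$. The square roots of the twisted bundle form a finite \'etale cover of the base. Hence every theta characteristic $\theta$ on the nearby smooth curves extends to a line bundle $L$ on the family, with
\begin{equation}\label{e:limit}
L|_Y=\theta_Y(N_Y),\qquad \theta_Y\text{ a theta characteristic on }Y.
\end{equation}
The map $\theta\mapsto(\theta_Y)_Y$ is a bijection which does not depend on the chosen branches. The parity of $\theta$ is the sum of the parities of the $\theta_Y$. On an elliptic curve, the only odd theta characteristic is the trivial bundle.

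Fix $\de\in\Odd$. At a point $C\cup_yE$ of $\D$ it has a limit $(\theta_C,\theta_E)$, and exactly one of the two is odd.

\begin{defn}\label{d:good}
Define a locally constant function $\eps_\de$ on $\D$ by setting $\eps_\de=1$ where $\theta_E$ is odd and $\eps_\de=-1$ where $\theta_E$ is even. Let $\D_\de\subset\D$ be the open subset where
\[
\eps_\de=1\text{ and }h^0(\theta_C)=0,\qquad\text{or}\qquad \eps_\de=-1\text{ and }h^0(\theta_C(-y))=0.
\]
Let $U_\de\subset M$ be the open subset where $h^0(\theta_\de)=1$.
\end{defn}

Consider the line bundle $\omega_\pi(\eps_\de\cE)$ on $\cC|_X$. Its restrictions to $C$ and $E$ are $K_C(2y)$ and $\cO_E$ if $\eps_\de=1$, and they are $K_C$ and $\cO_E(2y)$ if $\eps_\de=-1$. In both cases the fibre has a $g$-dimensional space of sections. So
\[
\mathbb E_\de=\pi_*\,\omega_\pi(\eps_\de\cE)
\]
is a vector bundle of rank $g$ on $X$, compatible with base change. Let $\mathbb P(\mathbb E_\de)$ be its bundle of lines.

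\begin{lem}\label{l:section}
The set $U_\de\cup\D_\de$ is open in $X$, and $\mathbb P(\mathbb E_\de)$ has a section over it with the following property. At each point, the chosen line is spanned by a section of $\omega_\pi(\eps_\de\cE)$ whose zero divisor avoids the node and is twice a divisor of degree $g-1$.
\end{lem}
\begin{proof}
Locally on $X$, the bundle $\theta_\de$ extends to a square root $L$ of $\omega_\pi(\eps_\de\cE)$. We claim that on a fibre over $\D_\de$ we have $h^0(L)=1$, and that a nonzero section does not vanish at $y$.

If $\eps_\de=1$, then $L$ restricts to $\theta_C(y)$ and $\cO_E$. As $h^0(\theta_C)=0$, Riemann--Roch shows that $\theta_C(y)$ has a single section up to scale, and it is nonzero at $y$. If $\eps_\de=-1$, then $L$ restricts to $\theta_C$ and $\theta_E(y)$. Here $\theta_C$ is odd and $h^0(\theta_C(-y))=0$, while $\theta_E$ is nontrivial. So each of the two bundles has a single section up to scale, and it is nonzero at $y$. This proves the claim.

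Since $h^0(L)\ge1$ on all smooth fibres, semicontinuity shows that $h^0(L)=1$ near each point of $U_\de\cup\D_\de$. So this set is open, and over it $\pi_*L$ is locally a line bundle compatible with base change. The square of a generator spans the required line, which does not depend on the local choice of $L$.
\end{proof}

The set $U_\de$ is nonempty: a general curve has $h^0(\theta_\de)=1$. (This also follows from Lemmas \ref{l:section} and \ref{l:good}, since $G$ is transitive on $\Odd$.)

\subsection{The relation and its boundary term}
The following proposition proves part $(i)$ of Theorem \ref{t:residue}, and describes $\rho_\de$ well enough for Section \ref{s:cycle}.

\begin{prop}\label{p:rho}
There are classes $\rho_\de\in H^{g-2}(\D;V)$, for $\de\in\Odd$, such that $\gamma\rho_\de=\rho_{\gamma\de}$ for $\gamma\in G$, the class $\iota_*\rho_\de$ is independent of $\de$, and
\begin{equation}\label{e:rho}
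\rho_\de=\tfrac12\eps_\de\,(A\varphi)^V+c_\de\,(A\Psi)^V+m_\de+w_\de .
\end{equation}
Here $c_\de\in H^0(\D;\Q)$, the class $m_\de$ lies in the span of $H^{>0}(\D;\Q)\cdot H^*(\D;V)$, and $w_\de$ restricts to zero on $\D_\de$.
\end{prop}

\begin{proof}
Fix one $\de$. It suffices to find a class of the form \eqref{e:rho} whose image under $\iota_*$ is $G$-invariant. Indeed, these conditions are preserved by averaging over the stabilizer of $\de$, and we can then define $\rho_{\gamma\de}=\gamma\rho_\de$.

\medskip\noindent\emph{Step 1: the relation.}
Take the closure in $\mathbb P(\mathbb E_\de)$ of the section from Lemma \ref{l:section}, and resolve its singularities. This gives a proper birational map $\mu:X'\to X$, with $X'$ smooth, which is an isomorphism over $U_\de\cup\D_\de$. Put $\nu=c_1(\cO(1))\in H^2(X';\Q)$.

The family over $X'$ carries a tautological section of $\omega_\pi(\eps_\de\cE)\otimes\pi^*\cO(1)$. Over $S=\mu^{-1}(M\cup\D_\de)$, its zero divisor satisfies the hypotheses of Lemma \ref{l:newton} with $d=g-1$. At points over $\D_\de$ this is Lemma \ref{l:section}. At points over $M$, the section is a nonzero differential on a smooth curve, and it is a limit of differentials whose zeros have even order, so its own zeros have even order.

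By Lemma \ref{l:newton} and \eqref{e:phi}, the $\Lambda^gH$-component of
\[
\mu^*\Big(A\cdot\exp\big(\tfrac12\iota_*(\eps_\de\varphi)\big)\Big)\cdot\exp\big(\tfrac12\nu\,\mu^*\Psi\big)
\]
vanishes on $S$. Now apply $\mu_*$. Put
\[
\zeta_j=\mu_*(\nu^j)\in H^{2j}(X;\Q),\qquad P=\sum_{j\ge0}\frac{\zeta_j\Psi^j}{2^jj!},
\]
so that $\zeta_0=1$. By the projection formula, the class
\[
e=\Big(A\cdot P\cdot\exp\big(\tfrac12\iota_*(\eps_\de\varphi)\big)\Big)^V\in H^g(X;V)
\]
vanishes on $M\cup\D_\de$. It therefore comes from cohomology with support in $\D\setminus\D_\de$. By the Thom isomorphism for $\D$,
\begin{equation}\label{e:w}
e=\iota_*w\quad\text{for some }w\in H^{g-2}(\D;V)\text{ with }w|_{\D_\de}=0 .
\end{equation}

\medskip\noindent\emph{Step 2: expanding the relation.}
Let $N\in H^2(\D;\Q)$ be the Euler class of the normal bundle. Since $\iota_*x\cdot\iota_*x'=\iota_*(Nxx')$, we have
\[
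\exp\big(\tfrac12\iota_*(\eps_\de\varphi)\big)=1+\iota_*\big(\tfrac12\eps_\de\varphi+Nx\big)
\]
for some $x\in H^*(\D;\Lambda^*H)$. Put $b_j=(A\Psi^j)^V/(2^jj!)$. This is a $G$-invariant class in $H^{g-2j}(X;V)$. We get
\begin{equation}\label{e:expand}
e=\sum_{j\ge0}\zeta_jb_j+\iota_*\big(\tfrac12\eps_\de(A\varphi)^V+m\big),
\end{equation}
where $m$ is a sum of multiples of $N$ and of the classes $\iota^*\zeta_j$ with $j\ge1$.

\medskip\noindent\emph{Step 3: for each $j$, either $b_j=0$ or $\zeta_j|_M$ is $G$-invariant.}
If $2j\le g-2$, the second alternative holds by Lemma \ref{l:level}$(i)$. If $2j>g$, then $b_j=0$ for degree reasons.

In the remaining cases $b_j$ has degree $0$ or $1$. In these degrees restriction from $X$ to $M$ is injective, and $b_j|_M$ lies in $H^{g-2j}(\G_g;V)$ because it is $G$-invariant. If $2j=g$, this group is zero since $V$ is nontrivial. If $2j=g-1$, then $V=V_{1^{g-2}}$, and the group is zero by Lemma \ref{l:level}$(ii)$ unless $g=5$.

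Finally let $g=5$ and $j=2$. By Clifford's theorem, a theta characteristic in genus $5$ can have $h^0\ge3$ only on a hyperelliptic curve. So $M\setminus U_\de$ has codimension at least $3$, and $H^4(M;\Q)\to H^4(U_\de;\Q)$ is injective. As $\mu$ is an isomorphism over $U_\de$, we get $\zeta_2|_M=(\zeta_1|_M)^2$. This is $G$-invariant by the first case.

\medskip\noindent\emph{Step 4: the class $\rho_\de$.}
Let $\bar\zeta_j$ be the average of $\zeta_j$ over $G$. If $j\ge1$ and $b_j\ne0$, then $\zeta_j-\bar\zeta_j$ vanishes on $M$ by Step 3, so it equals $\iota_*z_j$ for some $z_j\in H^{2j-2}(\D;\Q)$. For all other $j$ put $z_j=0$. Define
\[
\rho_\de=\tfrac12\eps_\de(A\varphi)^V+m+\sum_{j\ge1}z_j\,\iota^*b_j-w .
\]
By \eqref{e:w} and \eqref{e:expand}, $\iota_*\rho_\de=-\sum_j\bar\zeta_jb_j$, which is $G$-invariant. The term $j=1$ of the sum defining $\rho_\de$ is $\frac12z_1(A\Psi)^V$, with $z_1$ of degree $0$. The terms with $j\ge2$ are multiples of rational classes of positive degree. So $\rho_\de$ has the form \eqref{e:rho}.
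\end{proof}

\section{Non-vanishing on an abelian cycle}\label{s:cycle}
It remains to construct the map $f$ of Theorem \ref{t:residue}. We choose it so that the last three terms of \eqref{e:rho} vanish on $T\times\{0\}$ and the first does not.

\subsection{A torus of chains of elliptic curves}
Let $E_1,\ldots,E_g$ be copies of $\C/(\Z+i\Z)$, and let $v_j$ be the flat coordinate on $E_j$. For $s=(s_2,\ldots,s_{g-1})\in T$, mark the points
\[
p_j^-=0\in E_j\ \ (2\le j\le g),\qquad p_1^+=0\in E_1,\qquad p_j^+=s_j+\tfrac i2\in E_j\ \ (2\le j\le g-1).
\]
Identifying $p_j^+$ with $p_{j+1}^-$ for $1\le j\le g-1$ gives a chain of elliptic curves. We smooth its $j$th node by the plumbing equation
\[
(v_j-p_j^+)\,v_{j+1}=q_j,\qquad |q_j|\le\eta,
\]
where $\eta>0$ is small. The integral first homology of every curve in this family is identified with $\bigoplus_jH_1(E_j;\Z)$. A fixed symplectic basis of this group gives a level $2$ structure, and so a continuous map from the space of parameters $(s,q)$ to $\Mct$. The local system $H$ is trivial on this space.

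\begin{defn}
Let $B=\{|q_{g-1}|\le\eta\}$, and let $f:T\times B\to X$ be the restriction of this map to $q_1=\cdots=q_{g-2}=\eta$. Let $f_0:T\to\D$ be the restriction of $f$ to $q_{g-1}=0$.
\end{defn}

Thus $f_0(s)=C\cup_yE_g$, where $C$ is a smoothing of $E_1\cup\cdots\cup E_{g-1}$ and $y=p_{g-1}^+$.

The parameter $q_{g-1}$ is a local equation for $\D$, so $f$ is transverse to $\D$. The monodromy of the family over $T\times\partial B$ is trivial on integral homology. A fixed tangent vector at a point of $E_1$ away from the node gives a section of the family with a nonzero vertical tangent vector. So the monodromy lifts to $\I_{g,1}$, and part $(ii)$ of Theorem \ref{t:residue} holds.

\begin{rem}
The circle $\partial B$ gives the Dehn twist about the curve cutting off the last handle. Up to separating twists, the $g-2$ circles of $T$ give bounding pair maps, one in each of the handles $E_2,\ldots,E_{g-1}$. For $g=3$, abelian cycles of this kind play a central role in \cite{G3}.
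\end{rem}

\begin{lem}\label{l:scalar}
The map $f_0^*$ is zero on $H^k(\D;\Q)$ for all $k>0$.
\end{lem}
\begin{proof}
Let $2\le j\le g-1$. The involution $v_j\mapsto-v_j$ of $E_j$ fixes $p_j^-$ and sends $s_j+\frac i2$ to $-s_j+\frac i2$. So it gives an isomorphism from the curve with parameters $(s_j,q_{j-1},q_j)$ to the curve with parameters $(-s_j,-q_{j-1},-q_j)$, the other parameters being unchanged. This isomorphism preserves the level $2$ structure.

We can rotate the nonzero plumbing parameters back to $\eta$ without leaving $\D$. Hence $f_0$ is homotopic to its composite with the reflection $s_j\mapsto-s_j$. It follows that the image of $f_0^*$ is fixed by all $g-2$ reflections of $T$, and the only such classes in $H^*(T;\Q)$ have degree $0$.
\end{proof}

By \eqref{e:limit}, we can specify a theta characteristic on our family by giving theta characteristics $\theta_j$ on the $E_j$. Choose $\de\in\Odd$ so that $\theta_j$ is trivial only for $j=g$. Choose $\de'\in\Odd$ so that $\theta_j$ is trivial only for $j=g-1$. Then along $f_0$ we have
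\begin{equation}\label{e:signs}
\eps_\de=1,\qquad\eps_{\de'}=-1 .
\end{equation}

\begin{lem}\label{l:good}
If $\eta$ is small enough, the image of $f_0$ lies in $\D_\de\cap\D_{\de'}$.
\end{lem}
\begin{proof}
Let $C$ degenerate to the chain $C_0=E_1\cup\cdots\cup E_{g-1}$, and at each node choose the branch on the component with the larger index. By \eqref{e:limit}, $\theta_C$ specializes to a line bundle $L$ on $C_0$ with
\[
L|_{E_1}=\theta_1,\qquad L|_{E_j}=\theta_j(p_j^-)\quad(2\le j\le g-1).
\]
If $\theta_j$ is nontrivial, then it has no nonzero section, so a section of $\theta_j(p_j^-)$ that vanishes at $p_j^-$ is zero.

For $\de$, all of $\theta_1,\ldots,\theta_{g-1}$ are nontrivial. A section of $L$ vanishes on $E_1$, hence at $p_2^-$, hence on $E_2$, and so on. Thus $h^0(L)=0$.

For $\de'$, the same argument shows that a section of $L(-y)$ vanishes on $E_1,\ldots,E_{g-2}$. On $E_{g-1}$ this bundle is $\cO(p_{g-1}^--p_{g-1}^+)$, which is nontrivial of degree $0$. Thus $h^0(L(-y))=0$.

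These statements hold for all $s\in T$. By semicontinuity and the compactness of $T$, for small $\eta$ we get $h^0(\theta_C)=0$ for $\de$ and $h^0(\theta_C(-y))=0$ for $\de'$.
\end{proof}

\subsection{Evaluating the Abel--Jacobi classes}
Let $u_j\in H_1(E_j;\Q)$ be the class of the loop traced by $p_j^+$, for $2\le j\le g-1$. Let $\tau_j\in H^1(E_j;H)$ be the class given by the inclusion of $H_1(E_j;\Q)$ in $H$. Put
\[
x_j=ds_j\otimes u_j\in H^1(T;H),\qquad x=x_2\cdots x_{g-1},\qquad \Omega_j=\tfrac12\int_{E_j}\tau_j^2 .
\]
Then $\Omega_j$ spans $\Lambda^2H_1(E_j;\Q)$, and we may take $\Omega=\Omega_1+\cdots+\Omega_g$. Note that $x_j^2=0$ and $\Omega_jx_j=0$.

\begin{lem}\label{l:evaluate}
In $H^{g-2}(T;\Lambda^gH)$ we have
\[
f_0^*(A\varphi)_g=-(-1)^g\,\Omega_g\,x,\qquad f_0^*(A\Psi)_g=-\big(\Omega_1+(-1)^g\Omega_g\big)\,x .
\]
\end{lem}
\begin{proof}
The classes $A$, $\Psi$ and $\varphi$ are defined on the whole locus $q_{g-1}=0$ of the plumbing family, where $\varphi$ is the integral over $E_g$. So we may compute on the family of chains, where all $q_j$ are $0$. Its total space is the union of the products $T\times E_j$.

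For $1\le k\le g-1$, let $n_k\in H^1(T;H)$ be the pullback of $a$ along the section given by the $k$th node. By the K\"unneth formula, the restriction of $a$ to $T\times E_j$ is $\tau_j$ plus a class from $T$. Restricting to the section $v_j=0$ identifies that class, and we find
\[
a|_{T\times E_1}=\tau_1+n_1,\qquad a|_{T\times E_j}=\tau_j+n_{j-1}\quad(j\ge2).
\]
Restricting to the section $p_j^+$ instead gives
\begin{equation}\label{e:nodes}
n_j-n_{j-1}=x_j\qquad(2\le j\le g-1).
\end{equation}

The restriction of $K$ to $T\times E_j$ is the sum of the classes of the node sections on $E_j$. Each node lies on two components, so $\Phi(K/2)=\sum_k\log(1+n_k)$. That is,
\[
A=\prod_{k=1}^{g-1}(1+n_k).
\]
Only the term quadratic in $\tau_j$ contributes to an integral over $E_j$. Hence
\[
\int_{E_j}\log(1+n+\tau_j)=-\Omega_j\,(1+n)^{-2}\qquad\text{for }n\in H^1(T;H).
\]

For commuting variables $y_1,\ldots,y_d,n$, the part of degree $d$ of the power series $(1+n)^{-1}\prod_k(1+y_k)$ is $\prod_k(y_k-n)$. Taking $d=g-2$, we obtain
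\[
\big(A\cdot(1+n_l)^{-2}\big)_{g-2}=\prod_{k\ne l}(n_k-n_l)\qquad(1\le l\le g-1).
\]
We now compute the contribution of each $E_j$ to $(A\Psi)_g$, using \eqref{e:nodes} and $x_j^2=0$.
\begin{itemize}
\item For $j=1$ we have $l=1$. The product is $\prod_{k=2}^{g-1}(x_2+\cdots+x_k)=x$, and the contribution is $-\Omega_1x$.
\item For $2\le j\le g-1$ we have $l=j-1$. The product contains the factor $n_j-n_{j-1}=x_j$, and $\Omega_jx_j=0$. The contribution is $0$.
\item For $j=g$ we have $l=g-1$. The product is
\[
(-1)^{g-2}\prod_{k=1}^{g-2}(x_{k+1}+\cdots+x_{g-1})=(-1)^gx,
\]
and the contribution is $-(-1)^g\Omega_gx$.
\end{itemize}
The class $(A\varphi)_g$ is the last contribution alone, and $(A\Psi)_g$ is the sum of all of them.
\end{proof}

\subsection{Finishing the proof of Theorem \ref{t:residue}}
Parts $(i)$ and $(ii)$ have been proved, so we turn to $(iii)$. Put $u=u_2\wedge\cdots\wedge u_{g-1}$. The class $x$ takes the value $\pm u$ on the fundamental class of $T$.

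The vectors $u_j$ span an isotropic subspace orthogonal to $H_1(E_1;\Q)$ and $H_1(E_g;\Q)$. So both $u$ and $u\wedge(\Omega_1-\Omega_g)$ are killed by contraction. Also $u\wedge\Omega_j=0$ for $2\le j\le g-1$. In terms of \eqref{e:lefschetz}, this says that
\[
u\wedge(\Omega_1-\Omega_g)\in V_{1^g},\qquad u\wedge(\Omega_1+\Omega_g)=\Omega\wedge u\in\Omega\wedge V_{1^{g-2}},
\]
and both vectors are nonzero.

By Lemma \ref{l:evaluate}, the value of $(A\Psi)_g$ on $T$ lies in $\Omega\wedge V_{1^{g-2}}$ when $g$ is even, and in $V_{1^g}$ when $g$ is odd. In each case $V$ is the other one of these two summands. So
\[
f_0^*(A\Psi)^V=0 .
\]
The value of $(A\varphi)_g$ on $T$ is $\pm u\wedge\Omega_g$, which is half the difference of the two vectors above, up to sign. It has a nonzero component in both summands. So
\[
f_0^*(A\varphi)^V\ne0 .
\]

Now pull back \eqref{e:rho} along $f_0$, for $\de$ and for $\de'$. The second term vanishes, as we have just seen. The third vanishes by Lemma \ref{l:scalar}, and the fourth by Lemma \ref{l:good}. With \eqref{e:signs} we conclude that
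\[
f_0^*(\rho_\de-\rho_{\de'})=f_0^*(A\varphi)^V\ne0 .
\]
This proves Theorem \ref{t:residue}, and with it Theorem \ref{t:main} and Corollary \ref{c:level}.\qed

\begin{thebibliography}{99}
\bibitem{BBM} M. Bestvina, K.-U. Bux, D. Margalit, \emph{The dimension of the Torelli group}, J. Amer. Math. Soc. 23 (2010).
\bibitem{BD} S. K. Boldsen, M. Hauge Dollerup, \emph{Towards representation stability for the second homology of the Torelli group}, Geom. Topol. 16 (2012).
\bibitem{Bo} A. Borel, \emph{Stable real cohomology of arithmetic groups II}, in: Manifolds and Lie groups, Birkh\"auser, 1981.
\bibitem{CF1} T. Church, B. Farb, \emph{Representation theory and homological stability}, Adv. Math. 245 (2013).
\bibitem{CF2} T. Church, B. Farb, \emph{Parameterized Abel--Jacobi maps and abelian cycles in the Torelli group}, J. Topol. 5 (2012).
\bibitem{CvG} E. Colombo, B. van Geemen, \emph{Note on curves in a Jacobian}, Compositio Math. 88 (1993).
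\bibitem{Co} M. Cornalba, \emph{Moduli of curves and theta-characteristics}, in: Lectures on Riemann surfaces (Trieste, 1987), World Scientific, 1989.
\bibitem{G1} A. A. Gaifullin, \emph{On infinitely generated homology of Torelli groups}, arXiv:1803.09311.
\bibitem{G2} A. A. Gaifullin, \emph{Finite generation, algebraicity, and representation stability for homology of Torelli groups}, arXiv:2606.13517.
\bibitem{G3} A. A. Gaifullin, \emph{Finite generation of the second homology group of the genus three Torelli group}, arXiv:2611.20353.
\bibitem{Ha} R. Hain, \emph{Torelli groups and geometry of moduli spaces of curves}, in: Current topics in complex algebraic geometry, MSRI Publ. 28, 1995.
\bibitem{Ka} N. Kawazumi, \emph{A generalization of the Morita--Mumford classes to extended mapping class groups for surfaces}, Invent. Math. 131 (1998).
\bibitem{KRW} A. Kupers, O. Randal-Williams, \emph{On the cohomology of Torelli groups}, Forum Math. Pi 8 (2020).
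\bibitem{LS} J.-S. Li, B. Sun, \emph{Low degree cohomologies of congruence groups}, Sci. China Math. 62 (2019).
\bibitem{Me} G. Mess, \emph{The Torelli groups for genus 2 and 3 surfaces}, Topology 31 (1992).
\bibitem{Mi} D. Minahan, \emph{The acyclicity of the complex of homologous curves}, arXiv:2305.12548.
\bibitem{MP} D. Minahan, A. Putman, \emph{The second rational homology of the Torelli group}, preprint, 2025.
\bibitem{Mo} S. Morita, \emph{Families of Jacobian manifolds and characteristic classes of surface bundles I}, Ann. Inst. Fourier 39 (1989).
\bibitem{Mu} D. Mumford, \emph{Theta characteristics of an algebraic curve}, Ann. Sci. \'Ecole Norm. Sup. 4 (1971).
\bibitem{Pu} A. Putman, \emph{The stable cohomology of the moduli space of curves with level structures}, preprint, 2022.
\bibitem{Ts} B. Tshishiku, \emph{Borel's stable range for the cohomology of arithmetic groups}, J. Lie Theory 29 (2019).
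\end{thebibliography}
\end{document}
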